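\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{2}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title[Cooling state and tails for inelastic Boltzmann]{Convergence to the homogeneous cooling state and high-energy tails for the inelastic Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the spatially homogeneous Boltzmann equation in $\R^3$ with restitution coefficient $e\in[0,1)$ and collision rate $|v-v_*|^{\gamma}$, $\gamma\in(0,1]$. Ernst and Brito conjectured that every solution, once rescaled by its thermal speed, converges to a universal profile with stretched exponential tails. We prove this whenever $\gamma(1-e)$ is below a universal constant. The convergence holds in weighted total variation, with an algebraic rate, for every initial measure of finite energy other than a Dirac mass. The result covers all restitution coefficients, including $e=0$, for weakly hard potentials. It also covers nearly elastic hard spheres, where the known smallness condition depended on the initial datum. In addition, for all $\gamma$ and $e$, hard spheres included, we determine the exact constant in the exponential decay of any radial profile. The main tool is a splitting of the gain operator into a part absorbed by the loss term and a part controlled by the weak topology.
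\end{abstract}

\maketitle

\section{Introduction}
We investigate how a freely cooling granular gas forgets its initial state, and the shape of the velocity distribution that it selects. The model is the Cauchy problem
\begin{equation}\label{IBE}
\partial_t f=Q(f,f),\qquad f(0)=f_0,\qquad (t,v)\in\R^+\times\R^3,
\end{equation}
where the symmetric bilinear collision operator is defined on measures by
\begin{equation}\label{Q}
\begin{aligned}
\int\phi\;Q(f,g)&=\frac12\iint|u|^{\gamma}\,\A\phi(v,v_*)\,f(\mathrm{d}v)\,g(\mathrm{d}v_*),\\
\A\phi(v,v_*)&=\int_{\Sp}\big(\phi(v')+\phi(v'_*)-\phi(v)-\phi(v_*)\big)\dd\sigma .
\end{aligned}
\end{equation}
Here $\mathrm{d}\sigma$ is the uniform probability on the sphere, $u=v-v_*$, and
\[
v'=v-\frac\beta2\big(u-|u|\sigma\big),\qquad v'_*=v_*+\frac\beta2\big(u-|u|\sigma\big),\qquad \beta=\frac{1+e}{2}.
\]
The number $e\in[0,1]$ is the restitution coefficient, and $e=1$ gives elastic collisions. The exponent $\gamma\in[0,1]$ ranges from Maxwell molecules ($\gamma=0$) to hard spheres ($\gamma=1$). Collisions preserve mass and momentum, while
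\begin{equation}\label{dissip}
|v'|^2+|v'_*|^2\le|v|^2+|v_*|^2,\qquad \A(|\cdot|^2)=-\kappa|u|^2,\qquad \kappa:=\beta(1-\beta)=\frac{1-e^2}{4}.
\end{equation}

The datum $f_0$ is a probability measure with finite energy. We take it centered, and we exclude the stationary case $f_0=\delta_0$. Let $\gamma>0$. A \emph{solution} is a curve of probability measures with bounded energy that satisfies \eqref{IBE} against bounded continuous test functions, and whose moment of order $2+\gamma$ is locally integrable on $(0,\infty)$. The last condition gives a meaning to the energy dissipation. Solutions exist for every such $f_0$, and they have all moments at positive times, see Proposition \ref{Cauchy}.

Write $\theta(t)=\int|v|^2f(t,\mathrm{d}v)$, and let $\D_c$ be the push-forward by $v\mapsto cv$. The rescaled solution $g=\D_{\theta^{-1/2}}f$ has unit energy, and \eqref{dissip} gives
\begin{equation}\label{Haff}
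\frac{\mathrm{d}}{\mathrm{d}t}\theta^{-\gamma/2}=\gamma\kappa J(g),\qquad J(g):=\frac14\iint|u|^{2+\gamma}g(\mathrm{d}v)g(\mathrm{d}v_*)\ge\frac12 .
\end{equation}
We use the time variable $\tau=\int_1^t\theta^{\gamma/2}J(g)\dd t'$, for which $\theta=\theta(1)e^{-2\kappa\tau}$. In particular $\tau\to\infty$ as $t\to\infty$, since otherwise $\mathrm{d}\tau/\mathrm{d}t$ would stay bounded below. The equation becomes
\begin{equation}\label{RE}
\partial_\tau g+\kappa\nabla\cdot(vg)=\frac{1}{J(g)}\,Q(g,g),\qquad \int(1,v,|v|^2)\,g=(1,0,1).
\end{equation}
A \emph{profile} is a stationary probability solution $G$ of \eqref{RE} with a finite moment of order $2+\gamma$. Each profile generates a self-similar solution of \eqref{IBE}, known as a homogeneous cooling state.

Ernst and Brito \cite{EB1,EB2} conjectured that there is a single profile, that it attracts every rescaled solution, and that for $\gamma>0$ it decays like $e^{-A|v|^{\gamma}}$. For hard spheres this tail had been predicted in \cite{EP,vNE}. We refer to \cite{Vi} for a survey. The difficulty is that no substitute for the $H$-theorem is known when $e<1$.

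For Maxwell molecules, convergence to the profile was proved by Bobylev, Cercignani and Toscani \cite{BC,BCT} with the Fourier transform, see also \cite{CCC}. For hard spheres, Mischler and Mouhot constructed radial profiles \cite{MM1} and proved uniqueness of the profile for $e$ close to $1$ \cite{MM2}. They also proved convergence for data in $L^1_3$, under a smallness condition on $1-e$ that depends on the mass, the energy and the $L^1_3$ norm of the datum. For strong inelasticity and $\gamma>0$, the closest work is that of Alonso, Bagland, Ca\~nizo, Lods and Throm \cite{ABCLT1,ABCLT2}. They proved uniqueness of the profile for a one-dimensional model with small $\gamma$, and the idea of treating $\gamma$ as a small parameter is theirs. We know of no earlier uniqueness or convergence result in dimension three with $\gamma>0$ and $e$ far from $1$. As for the tail, its exponential order for hard spheres was established in an integral sense in \cite{BGP} and pointwise in \cite{MM1}, without identifying the constant $A$.

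The first contribution of this paper is a proof of the conjecture in the region
\begin{equation}\label{region}
\gamma\in(0,1],\qquad e\in[0,1),\qquad \gamma(1-e)\le\varepsilon_0,
\end{equation}
where $\varepsilon_0>0$ is a universal constant. Theorem \ref{Main} states that the profile $G$ is unique there, and that every solution satisfies
\[
\int(1+|v|^3)\,\big|\D_{\theta(t)^{-1/2}}f(t)-G\big|(\mathrm{d}v)\le C\,t^{-\eta/(\gamma\kappa)},\qquad t\ge1,
\]
with a universal $\eta>0$. The region \eqref{region} contains all restitution coefficients when $\gamma\le\varepsilon_0$. It also contains hard spheres with $1-e\le\varepsilon_0$, with no restriction on the datum. The second contribution is Theorem \ref{Tail}, which needs no smallness: every radial profile satisfies $\log G(v)\sim-A|v|^\gamma$ with $A=1/(\gamma\kappa J(G))$.

We do not prove uniqueness or attraction outside \eqref{region}, so these questions remain open for strongly inelastic hard spheres. The constant $\varepsilon_0$ comes from a compactness argument and is not explicit.

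Our method has features in common with the work of Alonso, Gamba and Taskovi\'c \cite{AGT} on the elastic equation. To bound a strong norm, they split the gain operator in two. One piece is small, and the loss term absorbs it through Duhamel's formula. The other piece is controlled by a weaker norm that has already been estimated. They also show that relaxation can be proved without first establishing any smoothness of the solution. We use a similar splitting for the difference of two solutions of \eqref{RE}, with total variation as the strong norm and the weak topology in place of the weaker norm. There are three steps.
\vspace{6pt}

1) Every solution of \eqref{RE} enters a fixed set of measures with bounded fourth moment, which depends neither on $(\gamma,e)$ nor on the datum.
\vspace{6pt}

2) Inside this set, normalized differences of solutions that tend weakly to zero also tend to zero in weighted total variation, provided the solutions approach a measure without atoms.
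\vspace{6pt}

3) When $\gamma(1-e)=0$, bounded ancient solutions are stationary, and those of the linearized equation vanish. By compactness, this gives a contraction in the region \eqref{region}.
\vspace{6pt}

The choice of the time $\tau$ matters. It gives all solutions the same drift term, so that no derivative is lost when two of them are subtracted. In step 2) we iterate Duhamel's formula, as in Vidav \cite{Vid}, and use the regularizing effect of two consecutive collisions, which was exploited for the elastic equation in \cite{Ab,LM}.

\subsection{Outline of the paper}
Section 2 contains the moment inequalities and the absorbing set. Section 3 deals with differences of solutions. Ancient solutions of the two limiting models are classified in Section 4. The two theorems are proved in Section 5. The Appendix covers the Cauchy problem and a lemma on image measures.

\subsection{Notation}
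For a signed measure $h$, we write $\|h\|$ for its total variation, and
\[
\|h\|_k=\int(1+|v|^k)\,|h|(\mathrm{d}v),\qquad m_k(g)=\int|v|^k g(\mathrm{d}v).
\]
Weak convergence is convergence against $C_c(\R^3)$. When $\|\cdot\|_k$ stays bounded, it extends to continuous test functions that are $o(|v|^k)$. We set
\[
R=\max\{|v|,|v_*|\},\qquad r=\min\{|v|,|v_*|\}.
\]
The part of \eqref{Q} involving $\phi(v')+\phi(v'_*)$ is the gain operator $Q^+$. Constants $c,C>0$ are universal unless stated otherwise, and $C_k$ depends only on $k$. For $\gamma>0$, solutions of \eqref{RE} are understood to have locally bounded moments of all orders. By Proposition \ref{Cauchy}, this includes all rescaled solutions and all profiles. For such a solution, $\D_{e^{-\kappa\tau}}g(\tau)$ is of class $C^1$ for every norm $\|\cdot\|_k$.

\section{Basic lemmas and a universal absorbing set}
We start with a Povzner inequality whose leading constant is exact and whose remainder is uniform as $\gamma\to0$. For $k\ge2$ define
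\[
\lambda_k:=1-\int_0^1\Big[\big(1-\beta(2-\beta)z\big)^{k/2}+(\beta^2z)^{k/2}\Big]\dd z .
\]
We shall use repeatedly the elementary bound
\begin{equation}\label{ugamma}
\big||u|^\gamma-|v|^\gamma\big|\le|v|^{\gamma-1}|v_*|,\qquad v\neq0,
\end{equation}
which follows from $(1+x)^\gamma\le1+x$ for $x\geq0$ and $(1-x)^\gamma\ge1-x$ for $x\in[0,1]$.

\begin{lemma}[Povzner inequality]\label{Povzner}
For $\gamma,e\in[0,1]$ and $k\ge2$,
\begin{align}
|u|^\gamma\int_{\Sp}\big(|v'|^k+|v'_*|^k\big)\dd\sigma&\le(1-\lambda_k)R^{k+\gamma}+C_kR^{k+\gamma-1}r,\label{P1}\\
|u|^\gamma\A(|\cdot|^k)&\le-\lambda_k\big(|v|^{k+\gamma}+|v_*|^{k+\gamma}\big)+C_kR^{k+\gamma-1}r.\label{P2}
\end{align}
Moreover, $\lambda_k>0$ for $k>2$, $1-\lambda_k\le5/k$, and
\begin{equation}\label{gaps}
\lambda_3\ge\frac32\kappa+\frac1{48},\qquad \lambda_4\ge2\kappa+\frac1{24}.
\end{equation}
\end{lemma}
\begin{proof}
By symmetry we may assume $|v_*|\le|v|$. If $v_*=0$, then
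\begin{equation}\label{rest}
|v'|^2=\big(1-\beta(2-\beta)z\big)|v|^2,\qquad |v'_*|^2=\beta^2z|v|^2,
\end{equation}
where $z=\frac12(1-\sigma\cdot v/|v|)$ is uniformly distributed on $[0,1]$. The integral in \eqref{P1} then equals $(1-\lambda_k)|v|^k$. On the ball $|v_*|\le|v|$, this integral is Lipschitz in $v_*$ with constant $C_k|v|^{k-1}$. Together with \eqref{ugamma}, this proves \eqref{P1}. Inequality \eqref{P2} follows from \eqref{P1}, \eqref{ugamma} and $r^{k+\gamma}\le R^{k+\gamma-1}r$.

The function $k\mapsto\lambda_k$ is strictly increasing and concave, with $\lambda_2=\kappa$. Since $\beta(2-\beta)\ge\frac34$, we have $1-\lambda_k\le\frac73(\frac k2+1)^{-1}\le5/k$. An explicit integration gives
\[
3(\lambda_4-2\kappa)=1-2\kappa-2\kappa^2-(1-\beta)^2\ge\tfrac18,
\]
because $\kappa\le\frac14$ and $1-\beta\le\frac12$. The bound on $\lambda_3$ follows by concavity.
\end{proof}

The margin in \eqref{gaps} means that the fourth moment decays faster than the square of the energy. The next lemma turns this into a bound that is uniform in the parameters.

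\begin{lemma}[Absorbing set]\label{Absorb}
There is a universal constant $X_0$ such that, for all $\gamma\in(0,1]$ and $e\in[0,1]$, every solution of \eqref{RE} on $[0,\infty)$ enters the convex set
\[
\K=\Big\{g\ge0\;:\;\int(1,v,|v|^2)\,g=(1,0,1),\quad m_4(g)\le X_0\Big\}
\]
in finite time and remains there. Each moment of the solution is bounded on $[0,\infty)$. With $L_0=(X_0+3)^{1/2}$, one has
\begin{equation}\label{Jbound}
\tfrac12\le J(g)\le\tfrac12L_0^{\gamma},\qquad g\in\K,\quad\gamma\in[0,1].
\end{equation}
\end{lemma}
\begin{proof}
Put $X=m_4\ge1$. Since $g$ is centered with unit energy, $\iint|u|^2gg_*=2$ and $\iint|u|^4gg_*\le2X+6$. By H\"older's inequality,
\[
J\le\tfrac12(X+3)^{\gamma/2}\le X^{\gamma/2}.
\]
Jensen's inequality for the probability $|v|^2g$ gives $m_{4+\gamma}\ge X^{1+\gamma/2}$. We also have $m_{3+\gamma}\le m_{4+\gamma}^{(3+\gamma)/(4+\gamma)}\le X^{-1/5}m_{4+\gamma}$. By \eqref{P2} and $m_1\le1$,
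\begin{equation}\label{momineq}
J\,\frac{\mathrm{d}m_k}{\mathrm{d}\tau}\le k\kappa Jm_k-\lambda_km_{k+\gamma}+C_km_{k+\gamma-1}.
\end{equation}
For $k=4$ this yields
\[
J\,\frac{\mathrm{d}X}{\mathrm{d}\tau}\le\Big(2\kappa\big(1+\tfrac3X\big)-\lambda_4+CX^{-1/5}\Big)m_{4+\gamma}.
\]
By \eqref{gaps}, the bracket is at most $-\frac1{48}$ when $X$ exceeds a universal number $X_0$. Hence $\mathrm{d}X/\mathrm{d}\tau\le-X/48$ whenever $X\ge X_0$. This proves the first assertion, and \eqref{Jbound} follows from the bound on $J$. Finally, since $J$ is bounded and $\gamma>0$, the right side of \eqref{momineq} is negative when $m_k$ is large, for each $k>2$.
\end{proof}

We also need the lower bound on the collision frequency, compare \cite[Lemma 2.1]{AGT}.

\begin{lemma}[Lower bound]\label{Lower}
For $g\in\K$ and $\gamma\in[0,1]$, one has $\int|v-v_*|^\gamma g(\mathrm{d}v_*)\ge c$ for all $v\in\R^3$.
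\end{lemma}
\begin{proof}
We have $\int|u|^2g(\mathrm{d}v_*)=1+|v|^2$ and $\int|u|^4g(\mathrm{d}v_*)\le C(1+|v|^2)^2$. By the Paley--Zygmund inequality, the set $\{v_*:|u|^2\ge\frac12\}$ has $g$-measure at least $c$.
\end{proof}

\section{Weighted estimates and strong convergence for differences of solutions}
Let $\gamma\in(0,1]$, and let $g_1,g_2$ be solutions of \eqref{RE} with values in $\K$. Set $\bar g=\frac12(g_1+g_2)\in\K$ and $a=1/J(g_1)$. Any constant multiple $h$ of $g_1-g_2$ has zero mass, momentum and energy, and solves
\begin{equation}\label{diff}
\partial_\tau h+\kappa\nabla\cdot(vh)=2a\,Q(\bar g,h)+\ell(h)\,Q(g_2,g_2),
\end{equation}
where
\begin{equation}\label{ell}
\ell(h)=-\frac{1}{2J(g_1)J(g_2)}\iint|u|^{2+\gamma}h(\mathrm{d}v)\,\bar g(\mathrm{d}v_*).
\end{equation}
To separate gain from loss, put $\nu=\bar g*|\cdot|^\gamma$ and $Kh=2Q^+(\bar g,h)$. Then
\begin{equation}\label{diff2}
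\partial_\tau h+\kappa\nabla\cdot(vh)+a\nu h=aKh+S,\qquad S:=-a\,(h*|\cdot|^\gamma)\,\bar g+\ell(h)\,Q(g_2,g_2).
\end{equation}
Since $3+\gamma\le4$, the definition of $\K$ gives $\|Q(g_2,g_2)\|_3\le C$ and $\|S\|_3\le C\|h\|_{2+\gamma}$. The propagator of the left side of \eqref{diff2} is
\[
U(\tau,s)h=\D_{e^{\kappa(\tau-s)}}(\chi h),\qquad \chi(v)=\exp\Big(-\int_s^\tau a(s')\,\nu\big(s',e^{\kappa(s'-s)}v\big)\dd s'\Big).
\]
By \eqref{Jbound} and Lemma \ref{Lower}, there is a universal $\nu_0>0$ such that
\begin{equation}\label{U}
\|U(\tau,s)h\|\le e^{-\nu_0(\tau-s)}\|h\|.
\end{equation}

\subsection{Large velocities}
The first estimate reduces the weighted norm to the unweighted one.

\begin{lemma}[Weighted estimate]\label{Weighted}
In the above setting,
\begin{equation}\label{west}
\frac{\mathrm{d}}{\mathrm{d}\tau}\|h\|_3\le-c\,\|h\|_{3+\gamma}+C\|h\|,
\end{equation}
where the derivative is taken from the right.
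\end{lemma}
\begin{proof}
After the dilation $\D_{e^{-\kappa\tau}}$, equation \eqref{diff2} is an ordinary differential equation in a space of measures. As $\epsilon\downarrow0$, we have $\|(1-\epsilon a\nu)h\|_3=\|h\|_3-\epsilon\|a\nu h\|_3+o(\epsilon)$. Therefore
\[
\frac{\mathrm{d}}{\mathrm{d}\tau}\|h\|_3\le3\kappa\int|v|^3|h|+a\big(\|Kh\|_3-\|\nu h\|_3\big)+\|S\|_3 .
\]
By \eqref{P2} and $\bar g\in\K$,
\begin{align*}
\|Kh\|_3-\|\nu h\|_3&\le\iint|u|^\gamma\big(1+|v_*|^3+\A(|\cdot|^3)\big)|h|(\mathrm{d}v)\,\bar g(\mathrm{d}v_*)\\
&\le-\lambda_3\int|v|^{3+\gamma}|h|+C\|h\|_{2+\gamma}.
\end{align*}
For $|v|\ge L_0$, \eqref{Jbound} gives $a|v|^\gamma\ge2$, so that $3\kappa|v|^3\le\frac32\kappa a|v|^{3+\gamma}$. Using \eqref{gaps}, we arrive at
\[
\frac{\mathrm{d}}{\mathrm{d}\tau}\|h\|_3\le-\frac a{48}\int|v|^{3+\gamma}|h|+C\|h\|_{2+\gamma}.
\]
Since $a\ge2/L_0$, the last term is absorbed by the first one outside a ball of universal radius.
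\end{proof}

\subsection{Splitting of the gain operator}
In the rest of this section we consider sequences with the following properties.
\begin{itemize}
\item[(H1)] The parameters $(\gamma_n,e_n)\in(0,1]\times[0,1]$ converge to $(\gamma_\infty,e_\infty)$. The corresponding solutions $g_{1,n},g_{2,n}$ of \eqref{RE} are defined on $[-n,0]$ and take values in $\K$. The measure $h_n$ is a constant multiple of $g_{1,n}-g_{2,n}$, and $\|h_n(\tau)\|_3\le1$ on $[-n,0]$.
\item[(H2)] There is a measure $G_\infty\in\K$ without atoms such that, for every $\tau\le0$, $g_{1,n}(\tau)$ and $g_{2,n}(\tau)$ converge weakly to $G_\infty$, and $h_n(\tau)$ converges weakly to $0$.
\end{itemize}
The objects introduced above now carry an index $n$. By (H1) and \eqref{west},
\begin{equation}\label{timeint}
\int_{-T}^0\|h_n\|_{3+\gamma_n}\dd\tau\le C(1+T),\qquad T\le n.
\end{equation}

For $\delta\in(0,\frac12)$, fix a continuous function $\zeta_\delta(v,v_*)\in[0,1]$ that equals $1$ on $\{|u|\ge2\delta,\ R\le1/\delta\}$ and vanishes outside $\{|u|\ge\delta,\ R\le2/\delta\}$. Let $K_n^\delta$ be the operator $K_n$ with $|u|^{\gamma_n}$ replaced by $\zeta_\delta|u|^{\gamma_n}$. Its norm in total variation is at most $C/\delta$. Since $G_\infty$ has no atoms,
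\[
\omega(\delta):=\delta+\sup_{w\in\R^3}G_\infty\big(\{|v-w|\le3\delta\}\big)\longrightarrow0\quad\text{as }\delta\to0 .
\]
By (H2), $\limsup_n\sup_w\bar g_n(\tau)(\{|v-w|\le2\delta\})\le\omega(\delta)$ for every $\tau$. On $\{R>1/\delta\}$ we have $|u|^{\gamma_n}\le2\delta R^2$. Hence, at each time,
\begin{equation}\label{small}
\limsup_{n\to\infty}\iint(1-\zeta_\delta)\,|u|^{\gamma_n}\,|h_n|(\mathrm{d}v)\,\bar g_n(\mathrm{d}v_*)\le C\omega(\delta).
\end{equation}
The truncated kernel $\zeta_\delta|u|^\gamma$ is jointly continuous in $(\gamma,v,v_*)$, up to $\gamma=0$. The same truncation therefore shows that $\nu_n(\tau,\cdot)$ converges locally uniformly to the continuous function $G_\infty*|\cdot|^{\gamma_\infty}$. Also, $a_n(\tau)\to1/J(G_\infty)$.

Estimate \eqref{small} says that $K_n-K_n^\delta$ is small. The operator $K_n^\delta$ need not be regularizing, because $\bar g_n$ may be singular. However, its second iterate is.

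\begin{lemma}[Two collisions]\label{Two}
Assume {\rm(H1)} and {\rm(H2)}. For fixed $s<\tau\le0$ and $\delta,\delta'\in(0,\frac12)$, set $\mathcal T_n=K_n^{\delta}(\tau)\,U_n(\tau,s)\,K_n^{\delta'}(s)$. Then $\|\mathcal T_nh_n(s)\|\to0$.
\end{lemma}
\begin{proof}
After changing $\sigma$ into $-\sigma$ in $v'_*$, both outgoing velocities take the form $v_*+cu+\frac\beta2|u|\sigma$, with $c=1-\frac\beta2$ or $c=\frac\beta2$. Consequently
\[
\mathcal T_n\delta_w=\sum_{c_1,c_2}\iint\Psi^{c_1,c_2}(n,w,v_1,v_2)\;\bar g_n(s,\mathrm{d}v_1)\,\bar g_n(\tau,\mathrm{d}v_2).
\]
Here $\Psi^{c_1,c_2}$ is the image of $\rho\dd\sigma_1\mathrm{d}\sigma_2$ under the map $(\sigma_1,\sigma_2)\mapsto y$, where
\begin{align*}
x_1&=v_1+c_1(w-v_1)+\tfrac{\beta_n}2|w-v_1|\sigma_1,\qquad x=e^{\kappa_n(\tau-s)}x_1,\\
y&=v_2+c_2(x-v_2)+\tfrac{\beta_n}2|x-v_2|\sigma_2,\\
\rho&=\zeta_{\delta'}(w,v_1)\,|w-v_1|^{\gamma_n}\;\chi_n(x_1)\;\zeta_\delta(x,v_2)\,|x-v_2|^{\gamma_n}.
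\end{align*}
The functions $\chi_n$ are continuous and converge locally uniformly. Thus $\rho$ is jointly continuous when $n$ ranges over the compact space $\mathbb N\cup\{\infty\}$, and it vanishes for $(w,v_1,v_2)$ outside a fixed ball. On $\{\rho>0\}$ we have $w\ne v_1$ and $x\ne v_2$, so $y$ and its differential in $(\sigma_1,\sigma_2)$ are continuous there.

Let us compute the rank of this differential. Variations of $\sigma_2$ span $\sigma_2^\perp$. Variations of $\sigma_1$ move $x$ by an arbitrary vector $\xi\in\sigma_1^\perp$, and they change $y\cdot\sigma_2$ by
\[
\xi\cdot\Big(c_2\sigma_2+\frac{\beta_n}2\,\frac{x-v_2}{|x-v_2|}\Big).
\]
So the rank is $3$ unless the vector in parentheses is parallel to $\sigma_1$. For each $\sigma_1$, this excludes at most two values of $\sigma_2$.

By Lemma \ref{Image}, each $\Psi^{c_1,c_2}$ is uniformly continuous in total variation. Hence the maps $w\mapsto\mathcal T_n\delta_w$ are uniformly bounded, equicontinuous, and supported in a fixed ball. Given $\epsilon>0$, a fine partition of unity $(\pi_j)$ on this ball and points $w_j\in\operatorname{supp}\pi_j$, independent of $n$, give
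\[
\Big\|\mathcal T_nh_n(s)-\sum_j\Big(\int\pi_j\,h_n(s)\Big)\mathcal T_n\delta_{w_j}\Big\|\le\epsilon .
\]
The sum is finite, and it tends to zero by (H2).
\end{proof}

We can now pass from weak to strong convergence.

\begin{proposition}\label{Strong}
Under {\rm(H1)} and {\rm(H2)}, $\|h_n(0)\|_3\to0$.
\end{proposition}
\begin{proof}
We first show that
\begin{equation}\label{source}
\int_{-T}^0\|S_n\|\dd\tau\to0\qquad\text{for every }T>0.
\end{equation}
At each time, $\int\zeta_\delta|u|^{\gamma_n}h_n(\mathrm{d}v)\to0$ uniformly in $v_*$, because the integrands form a precompact family of continuous functions of $v$ with a common compact support. With \eqref{small}, this gives $\|(h_n*|\cdot|^{\gamma_n})\bar g_n\|\to0$. In \e{}qref{ell}, the region $\{R>L\}$ contributes at most $CL^{-1}\|h_n\|_{3+\gamma_n}$, while the continuously truncated integral tends to zero at each time. By \eqref{timeint}, $\int_{-T}^0|\ell_n(h_n)|\dd\tau\to0$, and \eqref{source} follows.

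Next, Duhamel's formula for \eqref{diff2}, together with \eqref{U}, \eqref{small} and \eqref{source}, gives
\begin{equation}\label{Duh}
\begin{aligned}
&h_n(\tau)=\int_{\tau-T}^\tau a_n(s)\,U_n(\tau,s)K_n^\delta(s)h_n(s)\dd s+\mathcal R_n,\\
&\limsup_{n\to\infty}\|\mathcal R_n\|\le e^{-\nu_0T}+C\omega(\delta),
\end{aligned}
\end{equation}
for all $\tau\le0$, $T>0$ and $\delta\in(0,\frac12)$. Write this formula with $\delta'$ in place of $\delta$, and apply $K_n^\delta(\tau)$ to it. Lemma \ref{Two} and dominated convergence yield
\[
\limsup_{n\to\infty}\|K_n^\delta(\tau)h_n(\tau)\|\le\frac C\delta\big(e^{-\nu_0T}+\omega(\delta')\big).
\]
Letting $T\to\infty$ and $\delta'\to0$, we get $\|K_n^\delta(\tau)h_n(\tau)\|\to0$ for all $\tau$ and $\delta$. Therefore the integral in \eqref{Duh} tends to zero. Letting $T\to\infty$ and $\delta\to0$ there, we find $\|h_n(\tau)\|\to0$ for every $\tau\le0$. Finally, \eqref{west} implies
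\[
\|h_n(0)\|_3\le e^{-cT}+C\int_{-T}^0\|h_n(\tau)\|\dd\tau,
\]
and we conclude by sending $n$, and then $T$, to infinity.
\end{proof}

\section{Ancient solutions of the limiting models}
We turn to the parameters with $\gamma(1-e)=0$. In this section, an \emph{ancient} solution is a weakly continuous curve on $(-\infty,0]$ that solves its equation against $C^1_c$ test functions. We need to classify the ancient solutions of \eqref{RE}, and those of the linear problem
\begin{equation}\label{lin}
\partial_\tau h+\kappa\nabla\cdot(vh)=2a\,Q(\bar g,h),\qquad \int(1,v,|v|^2)\,h=0,\qquad \sup_{\tau\le0}\|h(\tau)\|_3<\infty.
\end{equation}

\subsection{Maxwell molecules}
When $\gamma=0$, we have $J\equiv\frac12$. The following argument is the Fourier contraction of \cite{BC,BCT}, adapted to ancient solutions.

\begin{lemma}\label{Maxwell}
Let $\gamma=0$ and $e\in[0,1]$.
\begin{itemize}
\item[(i)] If $a=2$ and $\bar g(\tau)\in\K$, then every ancient solution of \eqref{lin} vanishes.
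\item[(ii)] Equation \eqref{RE} has at most one ancient solution with values in $\K$. This solution is stationary and has no atoms.
\end{itemize}
\end{lemma}
\begin{proof}
A direct computation gives
\[
\A(v\otimes v)=\tfrac12\big((1-\beta)^2-1\big)u\otimes u+\tfrac16\beta^2|u|^2\,\mathrm{Id}.
\]
Hence the traceless matrix $P=\int v\otimes v\,h$ satisfies
\[
P'=\big(2\kappa+(1-\beta)^2-1\big)P=-\beta^2P.
\]
Being bounded on $(-\infty,0]$, it is zero. Thus all moments of $h$ up to order two vanish, and
\[
N:=\sup_{\tau\le0,\ \xi\ne0}|\xi|^{-3}|\widehat h(\tau,\xi)|<\infty .
\]
Put $\xi^-=\frac\beta2(\xi-|\xi|\sigma)$ and $\xi^+=\xi-\xi^-$. Bobylev's identity reads
\[
\widehat{Kh}(\xi)=\int_{\Sp}\big(\widehat h(\xi^+)\,\widehat{\bar g}(\xi^-)+\widehat h(\xi^-)\,\widehat{\bar g}(\xi^+)\big)\dd\sigma .
\]
The lengths $|\xi^\pm|$ are given by \eqref{rest}, so $|\widehat{Kh}(\xi)|\le(1-\lambda_3)N|\xi|^3$. Since $h$ has zero mass, \eqref{lin} becomes $\partial_\tau\widehat h-\kappa\,\xi\cdot\nabla\widehat h+2\widehat h=2\widehat{Kh}$. Integrating from $-\infty$, we obtain
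\[
\widehat h(\tau,\xi)=2\int_0^\infty e^{-2s}\,\widehat{Kh}(\tau-s,e^{\kappa s}\xi)\dd s,\qquad\text{so}\qquad N\le\frac{2(1-\lambda_3)}{2-3\kappa}\,N .
\]
By \eqref{gaps} the fraction is less than one, which proves (i).

The difference of two ancient solutions of \eqref{RE} in $\K$ solves \eqref{lin}, so they coincide. Comparing a solution with its translates in time shows that it equals a fixed measure $G$. It satisfies
\[
G=2\int_0^\infty e^{-2s}\,\D_{e^{\kappa s}}Q^+(G,G)\dd s.
\]
A pair with $v\ne v_*$ produces measures spread on spheres of positive radius, so $Q^+(G,G)(\{w\})=G(\{w\})^2$. The largest mass $\alpha$ of an atom of $G$ therefore satisfies $\alpha\le\alpha^2$. Since $G$ is centered with unit energy, $\alpha<1$, and hence $\alpha=0$.
\end{proof}

\subsection{Elastic collisions}
Let $e=1$ and $\gamma\in(0,1]$, and let $M$ be the centered Maxwellian with unit mass and energy. We use two known results for this kernel.
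\begin{itemize}
\item[(E1)] (Lu and Mouhot \cite{LM}.) There are $C,\lambda>0$, depending only on $\gamma$, such that every conservative measure solution of \eqref{IBE} with the mass, momentum and energy of $M$ satisfies $\|f(t)-M\|_2\le Ce^{-\lambda t}$.
\item[(E2)] (\cite[Proposition 5.3]{AGT}, and \cite{GMM} for hard spheres.) The operator $\mathcal L=2Q(M,\cdot)$, with domain $L^1_{3+\gamma}$, generates a strongly continuous semigroup on $L^1_3$. There are $C,\lambda>0$, depending on $\gamma$, such that $\|e^{t\mathcal L}h\|_3\le Ce^{-\lambda t}\|h\|_3$ whenever $h$ has zero mass, momentum and energy.
\end{itemize}

\begin{lemma}\label{Elastic}
Let $e=1$ and $\gamma\in(0,1]$.
\begin{itemize}
\item[(i)] If $\bar g=M$ and $a>0$ is constant, then every ancient solution of \eqref{lin} with $\|h\|_{3+\gamma}\in L^1_{\rm loc}((-\infty,0])$ vanishes.
\item[(ii)] The only ancient solution of \eqref{RE} with values in $\K$ is $M$.
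\end{itemize}
\end{lemma}
\begin{proof}
Here $\kappa=0$. By \eqref{Jbound}, a change of time turns an ancient solution of \eqref{RE} in $\K$ into an ancient conservative solution of \eqref{IBE}. Applying (E1) from an initial time tending to $-\infty$ gives (ii).

For (i), fix $v$ and $\sigma$. The maps $v_*\mapsto v'$ and $v_*\mapsto v'_*$ have nonzero Jacobian almost everywhere, so $Q^+(M,h)$ is absolutely continuous. The singular part of $h$ therefore solves $\partial_\tau h_{\rm sing}=-a\nu h_{\rm sing}$. As it is bounded on $(-\infty,0]$ and $\nu\ge c$, it is zero. Thus $h$ is an absolutely continuous curve in $L^1_3$, lying in the domain of $\mathcal L$ at almost every time, with $\partial_\tau h=a\mathcal Lh$. It follows that $h(\tau)=e^{aT\mathcal L}h(\tau-T)$ for all $T>0$, and (E2) gives $h=0$.
\end{proof}

\section{Convergence towards the cooling state and tail of the profile}
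\subsection{Convergence}
The results of the last two sections combine into a contraction estimate.

\begin{proposition}\label{Contraction}
There are universal constants $\varepsilon_0,T>0$ with the following property. If $(\gamma,e)$ satisfies \eqref{region}, then any two solutions of \eqref{RE} on $[0,T]$ with values in $\K$ satisfy
\[
\|g_1(T)-g_2(T)\|_3\le\frac12\sup_{0\le\tau\le T}\|g_1(\tau)-g_2(\tau)\|_3 .
\]
\end{proposition}
\begin{proof}
Suppose that this fails for $(\varepsilon_0,T)=(1/n,n)$, for every $n$. We translate in time, normalize the difference, and pass to a subsequence. This gives sequences satisfying (H1), with $\gamma_\infty(1-e_\infty)=0$ and
\begin{equation}\label{contra}
\|h_n(0)\|_3>\tfrac12 .
\end{equation}

For $\phi\in C_c^1$, the functions $\int\phi\,g_{i,n}$ and $\int\phi\,h_n$ are uniformly Lipschitz in time. After a further extraction, $g_{i,n}(\tau)\to g_i(\tau)\in\K$ and $h_n(\tau)\to h(\tau)$ weakly, for every $\tau\le0$. Since $|\A\phi|\le C_\phi\min\{1,|u|\}$, the function $|u|^\gamma\A\phi$ is jointly continuous in $(\gamma,e,v,v_*)$, including at $\gamma=0$ and $u=0$. The bound on $m_4$ gives the convergence of $J(g_{i,n})$. Therefore $g_1$ and $g_2$ are ancient solutions of \eqref{RE} for the parameters $(\gamma_\infty,e_\infty)$. By Lemma \ref{Maxwell}(ii) or Lemma \ref{Elastic}(ii), both are equal to one stationary measure $G_\infty$ without atoms.

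Now we pass to the limit in \eqref{diff}. The limit $h$ has zero mass, momentum and energy, and $\|h\|_3\le1$. The last term of \eqref{diff} is bounded, and it tends weakly to zero at each time, for one of two reasons.
\begin{itemize}
\item If $\gamma_\infty=0$, then $\ell_n(h_n)\to-2\iint|u|^2h(\mathrm{d}v)G_\infty(\mathrm{d}v_*)=0$.
\item If $\gamma_\infty>0$, then $e_\infty=1$, and $Q(g_{2,n},g_{2,n})$ converges weakly to $Q(M,M)=0$.
\end{itemize}
Hence $h$ is an ancient solution of \eqref{lin} with $\bar g=G_\infty$ and $a=1/J(G_\infty)$. By \eqref{timeint} and Fatou's lemma, $\|h\|_{3+\gamma_\infty}$ is locally integrable. Lemma \ref{Maxwell}(i) or Lemma \ref{Elastic}(i) gives $h=0$.

Thus (H2) holds, and Proposition \ref{Strong} contradicts \eqref{contra}.
\end{proof}

We are ready for the main result.

\begin{theorem}[Attraction to the homogeneous cooling state]\label{Main}
There are universal constants $\varepsilon_0,\eta>0$ such that the following holds whenever $\gamma\in(0,1]$, $e\in[0,1)$ and $\gamma(1-e)\le\varepsilon_0$.
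\begin{itemize}
\item[(i)] There is exactly one profile $G$, and it is radial.
\item[(ii)] Let $f_0\ne\delta_0$ be a centered probability measure with finite energy, and let $f$ be a solution of \eqref{IBE}. There is a constant $C_f$, depending on $f$, $\gamma$ and $e$, such that
\[
\big\|\D_{\theta(t)^{-1/2}}f(t)-G\big\|_3\le C_f\,t^{-\eta/(\gamma\kappa)},\qquad t\ge1 .
\]
\item[(iii)] With $A=1/(\gamma\kappa J(G))$, one has $\theta(t)\sim(A/t)^{2/\gamma}$ as $t\to\infty$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $g_1,g_2$ be solutions of \eqref{RE} that lie in $\K$ for $\tau\ge\tau_0$. The function $N(\tau)=\sup_{s\ge\tau}\|g_1(s)-g_2(s)\|_3$ is bounded by a universal constant for $\tau\geq\tau_0$. By Proposition \ref{Contraction}, it satisfies $N(\tau+T)\le\frac12N(\tau)$. Setting $\eta=T^{-1}\log2$, we get
\begin{equation}\label{expdecay}
\|g_1(\tau)-g_2(\tau)\|_3\le Ce^{-\eta(\tau-\tau_0)},\qquad\tau\ge\tau_0 .
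\end{equation}

Take any rescaled solution $g$, which exists by Proposition \ref{Cauchy}. By Lemma \ref{Absorb} it enters $\K$, and we may apply \eqref{expdecay} to $g$ and $g(\cdot+s)$, for any $s\ge0$. Hence $g(\tau)$ converges in $\|\cdot\|_3$ to some $G\in\K$. Passing to the limit in \eqref{RE} shows that $G$ is a profile. Every profile belongs to $\K$, by Lemma \ref{Absorb}, so \eqref{expdecay} gives uniqueness. Rotations map profiles to profiles, and therefore $G$ is radial.

For (ii), apply \eqref{expdecay} to the rescaled solution and $G$, and note that by \eqref{Haff}
\[
e^{\gamma\kappa\tau}=\big(\theta(t)/\theta(1)\big)^{-\gamma/2}\ge1+\tfrac12\gamma\kappa\,\theta(1)^{\gamma/2}(t-1).
\]
Finally, $J(g)\to J(G)$, and (iii) follows from \eqref{Haff}.
\end{proof}

\begin{remark}
Part (iii) is Haff's law, with a prefactor that does not depend on the datum. Outside the region \eqref{region}, Lemma \ref{Absorb} and \eqref{Haff} still show that all limit points of $\theta(t)^{-\gamma/2}/(\gamma\kappa t)$ lie in $[\frac12,\frac12L_0]$.
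\end{remark}

\subsection{High-energy tail}
The constant of Haff's law also governs the tail of the profile. The lower bound comes from the loss term alone. For the upper bound we show that the loss term absorbs the gain term at large velocities, once an exponential moment of half the rate is known.

\begin{theorem}[Exact exponential tail]\label{Tail}
Let $\gamma\in(0,1]$ and $e\in[0,1)$ be arbitrary, and let $G$ be a radial profile. Then $G$ has a density, and
\[
\lim_{|v|\to\infty}\frac{\log G(v)}{|v|^\gamma}=-A,\qquad A=\frac1{\gamma\kappa J(G)} .
\]
\end{theorem}
This applies to the profile of Theorem \ref{Main}, and to the hard-sphere profiles of \cite{MM1}.

\begin{proof}
Put $a=1/J(G)$ and $\nu=G*|\cdot|^\gamma$. Then $G\in\K$ and
\begin{equation}\label{stat}
\kappa\nabla\cdot(vG)+a\nu G=aQ^+(G,G),\qquad \big|\nu(v)-|v|^\gamma\big|\le|v|^{\gamma-1},
\end{equation}
where the inequality comes from \eqref{ugamma}.

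\emph{Lower bound.} Since $\gamma>0$, the measure $Q^+(G,G)$ has no atoms. Testing \eqref{stat} with cutoffs that shrink to the origin gives $G(\{0\})=0$. Let $\pi$ be the law of $\varrho=|v|$ under $G$, and set
\[
\Lambda(\varrho)=\frac a\kappa\int_1^\varrho\frac{\nu(x)}x\dd x=A\varrho^\gamma+O(\log\varrho)\qquad\text{as }\varrho\to\infty.
\]
By \eqref{stat}, $(e^{\Lambda}\varrho\,\pi)'\ge0$ in the sense of distributions on $(0,\infty)$. Hence $G$ has a density, and
\begin{equation}\label{mono}
\varrho\longmapsto\varrho^3G(\varrho)\,e^{\Lambda(\varrho)}\quad\text{is nondecreasing.}
\end{equation}
This function is not identically zero, so $\liminf|v|^{-\gamma}\log G(v)\ge-A$.

\emph{Exponential moments.} Fix $b_0<A$. For $b\in[0,b_0]$ and $N\ge1$, let
\[
w(v)=\exp\big(b\min\{|v|,N\}^\gamma\big),\qquad Y_N(b)=\int(1+|v|)\,w\,G\dd v .
\]
If $|v_*|\le|v|$, then \eqref{dissip} shows that $|v'|^\gamma$ and $|v'_*|^\gamma$ are at most $|v|^\gamma+\frac12|v_*|^\gamma$. Therefore $w(v')$ and $w(v'_*)$ are at most $w(v)w(v_*)^{1/2}$.

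Suppose that $Y_N(b/2)\le L$. We test \eqref{stat} with $\phi=|v|^kw$, which satisfies $v\cdot\nabla\phi\le(k+b\gamma|v|^\gamma)\phi$, and we bound the gain term by \eqref{P1}. After division by $a$, this gives
\[
\Big(1-\frac bA-\frac{5L}k\Big)\int|v|^{k+\gamma}wG\dd v\le C_k(1+L)\int\big(|v|^k+|v|^{k+\gamma-1}\big)wG\dd v .
\]
Choose $k\geq2$ so large that $5L/k\le\frac12(1-b_0/A)$. The right side is then absorbed by the left side outside a ball that does not depend on $b$ or $N$, and $w$ is uniformly bounded on that ball. We obtain a finite number $F(L)$, independent of $b\le b_0$ and $N$, such that
\begin{equation}\label{boot}
Y_N(b/2)\le L\quad\Longrightarrow\quad\int(1+|v|)^2\,w\,G\dd v\le F(L).
\end{equation}
The last integral dominates both $Y_N(b)$ and $Y_N'(b)$. Since $Y_N(0)\le2$, it follows that $Y_N(b)\le3$ for all $b\le\min\{b_0,1/F(3)\}$. Each application of \eqref{boot} doubles the admissible value of $b$, so finitely many of them bound $Y_N(b_0)$ uniformly in $N$. Hence $\int e^{b_0|v|^\gamma}G\dd v<\infty$.

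\emph{Upper bound.} The derivative $\Lambda'$ is bounded on $[1,\infty)$. So \eqref{mono} gives, for $\varrho\ge1$,
\[
\varrho^3G(\varrho)\le C\int_\varrho^{\varrho+1}x^3G(x)\dd x\le C\varrho\,e^{-b_0\varrho^\gamma},
\]
with constants depending on $G$, $\gamma$, $e$ and $b_0$. Since $b_0<A$ is arbitrary, the proof is complete.
\end{proof}

\section{Appendix}
\subsection{The Cauchy problem}
The following facts are proved by the classical arguments of \cite{MW}, see also \cite{MM1}. We include the proof because our data are measures.

\begin{proposition}\label{Cauchy}
Let $\gamma\in(0,1]$ and $e\in[0,1]$. For every centered probability measure $f_0$ with finite energy, \eqref{IBE} has a solution. Every solution is centered, and it is of class $C^1$ on $(0,\infty)$ for each norm $\|\cdot\|_k$. If $f_0\ne\delta_0$, then $\theta(t)>0$ for all $t$.
\end{proposition}
\begin{proof}
Let $f$ be a solution. By dominated convergence, test functions of linear growth are admissible on $[0,\infty)$, and those of quadratic growth are admissible on $(0,\infty)$. In particular the momentum is conserved.

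Suppose that $m_k(f(t_0))<\infty$ for some $k>2$ and $t_0>0$. For $N\geq1$, let $\Psi_N(E)=E^{k/2}$ on $[0,N]$, continued by its tangent line. This function is increasing and superadditive, so \eqref{dissip} gives
\begin{equation}\label{trunc}
|u|^\gamma\A\big(\Psi_N(|\cdot|^2)\big)\le|u|^\gamma\big(\Psi_N(R^2+r^2)-\Psi_N(R^2)\big)\le C_kr^2\big(1+\Psi_N(R^2)\big).
\end{equation}
By Gronwall's lemma, $m_k$ is locally bounded on $[t_0,\infty)$. Letting $N\to\infty$, Fatou's lemma and \eqref{P2} then show that $m_{k+\gamma}$ is locally integrable there. We start from $k=2+\gamma$ and iterate, and find that all moments are locally bounded on $(0,\infty)$. The bound $\|Q(f,g)\|_k\le C_k\|f\|_{k+\gamma}\|g\|_{k+\gamma}$ now gives the $C^1$ regularity. Since the collision frequency is $O(1+|v|)$, Duhamel's formula gives $f(t)\ge e^{-C_0t(1+|v|)}f_0$, with $C_0$ depending on the energy bound. So $f(t)=\delta_0$ forces $f_0=\delta_0$.

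To prove existence, assume first that $f_0$ has compact support, and replace $|u|^\gamma$ by $\min\{|u|^\gamma,n\}$. Picard iteration gives global solutions, which are uniformly Lipschitz in total variation. By \eqref{trunc}, their moments are locally bounded uniformly in $n$. Any weak limit is a solution of \eqref{IBE}. By \eqref{P2} and Jensen's inequality, it satisfies $m_k(t)\le C(1+t^{-k/\gamma})$, with $C$ depending only on $k$, $\gamma$, $e$ and a bound on the initial energy. This estimate allows us to pass to the limit along compactly supported approximations of a general datum.
\end{proof}

\subsection{Continuity of image measures}
The next lemma is an elementary case of known results on convergence in variation of induced measures, see \cite{ABP}.

\begin{lemma}\label{Image}
Let $P$ be a compact metric space, $\Sigma=\Sp\times\Sp$, and let $\rho:P\times\Sigma\to[0,\infty)$ be continuous. Let $y:P\times\Sigma\to\R^3$ be such that $y$ and $\mathrm{d}_\sigma y$ are continuous on $\{\rho>0\}$. Assume that, for each $p$, $\mathrm{d}_\sigma y(p,\cdot)$ has rank $3$ almost everywhere on $\{\rho(p,\cdot)>0\}$. Then the image of $\rho(p,\cdot)\dd\sigma$ under $y(p,\cdot)$ depends continuously on $p$ in total variation.
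\end{lemma}
\begin{proof}
Fix $p_0$, and let $\Omega\subset\Sigma$ be the open set where $\rho(p_0,\cdot)>0$ and $\mathrm{d}_\sigma y(p_0,\cdot)$ has rank $3$. Taking images does not increase total variation. So, up to an arbitrarily small error for $p$ near $p_0$, we may replace $\rho(p,\cdot)$ by a fixed function $\tilde\rho\in C_c(\Omega)$.

By a partition of unity, we may assume that $\tilde\rho$ is supported in a small coordinate ball on which, for a suitable coordinate $z$, the map $(y(p_0,\cdot),z)$ is a diffeomorphism onto an open subset of $\R^4$. The same holds for $(y(p,\cdot),z)$ when $p$ is near $p_0$, and the inverse maps converge locally in $C^1$ as $p\to p_0$. By the change of variables formula, the image densities on $\R^4$ converge uniformly, and their supports stay bounded. Integrating in $z$ gives the result.
\end{proof}

\end{document}
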